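# Symplectomorphism groups of irrational ruled surfaces and moduli of vector bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the homotopy type of the symplectomorphism group of every symplectic $S^2$-bundle over a closed oriented surface of positive genus. Its classifying space has the homotopy type of the moduli stack of complex ruled surfaces on which the symplectic class is Kähler. For the nontrivial bundle with small base, the Hamiltonian group is the loop space of the moduli space of stable rank two bundles. We deduce the symplectic isotopy conjecture for these manifolds and compute the rational cohomology ring of $B\mathrm{Ham}$. The analytic input is a Nakai–Moishezon criterion for every tamed almost complex four-manifold with $b^+=1$.

## 1. Introduction

### 1.1 Setting

Let $\Sigma$ be a closed oriented surface of genus $g\ge1$. Let $E\to\Sigma$ be a smooth complex vector bundle of rank two and degree $e\in\{0,1\}$, and let $\pi:M=\mathbb P(E)\to\Sigma$. For $e=0$ this is $\Sigma\times S^2$, and for $e=1$ it is the nontrivial bundle. We identify $H_2$ with $H^2$. Let $F$ be the fibre class and $A$ the real class with $A^2=0$ and $A\cdot F=1$.

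A flat $SO(3)$-connection on $M$ extends the unit area form of the fibres to a closed form $\tau$ in class $A$. With $\sigma$ a unit area form on $\Sigma$, put
$$\omega_\lambda=\tau+\lambda\pi^*\sigma,\qquad a_\lambda=[\omega_\lambda]=A+\lambda F,\qquad \lambda>0 .$$
Up to diffeomorphism and scale these are all the symplectic forms on $M$, and cohomologous symplectic forms on $M$ are diffeomorphic [LM].

A section of self-intersection $-n$ has $n\equiv e \pmod 2$, class $A-\frac n2F$, and area $\lambda-\frac n2$. Set
$$m=\min\{n\in\mathbb Z: n\ge2\lambda,\ n\equiv e \bmod 2\},\qquad d=m+g-1 .$$
All spaces carry the $C^\infty$ topology. The symbol $\simeq$ denotes weak homotopy equivalence, and $Y/\!/H$ is the Borel construction.

### 1.2 Previous results

In genus zero, the symplectomorphism groups were determined by Gromov [Gr], Abreu–McDuff [AM] and Abreu–Granja–Kitchloo [AGK]. In positive genus the results were partial.

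* For $\Sigma\times S^2$, McDuff [M2] identified the limit as $\lambda\to\infty$. She proved that $\mathrm{Symp}\cap\mathrm{Diff}_0$ is connected for $\lambda>\lfloor g/2\rfloor$ and conjectured this for all $\lambda$. This became the symplectic isotopy conjecture for ruled surfaces [MS, Problem 14]. She also asked for the structure of the group when $g=1$ and $\lambda\le1$.
* Buşe [Bu1] found nontrivial higher Samelson products in these groups. For $k\ge\lfloor g/2\rfloor$, she proved in [Bu2] that the homotopy type is constant for $\lambda\in(k,k+1]$, with a Samelson product in $\pi_{4k+2g}$ that dies when $\lambda>k+1$.
* Shevchishin–Smirnov [SS] proved the isotopy conjecture for the nontrivial bundle over $T^2$.

To our knowledge, the homotopy type had not been determined for any $g\ge1$ and any $\lambda$.

### 1.3 New results

Let $\mathcal H$ be the group of diffeomorphisms of $M$ that cover an orientation-preserving diffeomorphism of $\Sigma$ and are projective linear on fibres. Let $\mathcal G\subset\mathcal H$ be the subgroup covering the identity. Its identity component is $\mathcal G_0=\Gamma(SL(E))/\{\pm1\}$, and $\pi_0\mathcal G=H^1(\Sigma;\mathbb Z/2)$.

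Let $\mathcal C$ be the space of complex structures on $M$ that are standard on the fibres and make $\pi$ holomorphic for some positively oriented complex structure $j$ on $\Sigma$. Let $\mathcal B\subset\mathcal C$ be the subspace with one fixed $j$. It is the affine space of holomorphic structures on $E$ with fixed determinant. Let $\mathcal B_\lambda\subset\mathcal B$ and $\mathcal C_\lambda\subset\mathcal C$ consist of the structures with no holomorphic section of self-intersection $\le-2\lambda$. Thus $\mathcal B_\lambda$ is a finite union of Harder–Narasimhan strata.

**Theorem A.** *For all $g\ge1$, $e\in\{0,1\}$ and $\lambda>0$:*

1. *$B\mathrm{Symp}(M,\omega_\lambda)\simeq\mathcal C_\lambda/\!/\mathcal H$, and there is a homotopy fibration*
$$\mathcal B_\lambda/\!/\mathcal G\longrightarrow B\mathrm{Symp}(M,\omega_\lambda)\longrightarrow B\mathrm{Diff}^+(\Sigma).$$
2. *$B\mathrm{Ham}(M,\omega_\lambda)\simeq\mathcal B_\lambda/\!/\mathcal G_0$.*
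3. *The space of integrable complex structures compatible with $\omega_\lambda$ is weakly contractible.*

In particular, for fixed $g$ and $e$ these homotopy types depend only on $m$.

**Corollary B.**

1. *If $e=1$ and $\lambda\le\frac12$, then $B\mathrm{Ham}(M,\omega_\lambda)\simeq N_g$, the moduli space of stable rank two bundles with fixed odd determinant. If $e=0$ and $\lambda\le1$, then*
$$B\mathrm{Ham}(M,\omega_\lambda)\simeq \mathrm{Hom}(\pi_1\Sigma,SU(2))/\!/SO(3).$$
2. *For every symplectic form on $M$, a symplectomorphism that is smoothly isotopic to the identity is symplectically isotopic to it. For $g\ge2$ there is an exact sequence*
$$1\to H^1(\Sigma;\mathbb Z/2)\to\pi_0\mathrm{Symp}(M,\omega_\lambda)\to\pi_0\mathrm{Diff}^+(\Sigma)\to1 .$$
3. *Let $R=\mathbb Q[\alpha,\beta]\otimes\Lambda(\psi_1,\dots,\psi_{2g})$, with $\alpha,\psi_i,\beta$ of degrees $2,3,4$. Then $H^*(B\mathrm{Ham}(M,\omega_\lambda);\mathbb Q)$ is the quotient of $R$ by the relations (6.1). Its Poincaré series is*
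$$\frac{(1+t^3)^{2g}-t^{2d}(1+t)^{2g}}{(1-t^2)(1-t^4)} .$$
*So the homotopy type of $B\mathrm{Ham}$ changes exactly when $m$ does.*
4. *Let $e=0$ and $k<\lambda\le k+1<\lambda'$, for any integer $k\ge0$. The kernel of $\pi_{4k+2g}\mathrm{Symp}(M,\omega_\lambda)\to\pi_{4k+2g}\mathrm{Symp}(M,\omega_{\lambda'})$ is infinite cyclic. It has a generator $\rho$ such that $d!\,\rho$ lies in the $d$-fold Samelson product of a loop with itself, where $d=2k+g+1$.*

For example, take $e=1$ and $\lambda\le\frac12$. The Hamiltonian group is weakly contractible for $g=1$. For $g=2$ it is the loop space of a smooth intersection of two quadrics in $\mathbb{CP}^5$.

The obstacle in [M2] was that inflation needs embedded curves, which an arbitrary almost complex structure need not provide. We remove it by inflating along arbitrary singular curves. This gives the following theorem.

**Theorem C.** *Let $(X,\omega)$ be a closed connected symplectic four-manifold with $b^+=1$, and let $J$ be any $\omega$-tame almost complex structure. A class $a\in H^2(X;\mathbb R)$ contains a symplectic form taming $J$ if and only if $a^2>0$, $a\cdot[\omega]>0$, and $a\cdot C>0$ for every irreducible $J$-curve $C$ with $C^2<0$.*

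For almost Kähler $J$ with $b^+=1$, the tame and compatible cones agree [LZ]. So Theorem C answers the Nakai–Moishezon question [Z, Question 1.4] for $b^+=1$. Zhang [Z] had proved it for generic $J$, for $\mathbb{CP}^2\#k\overline{\mathbb{CP}}{}^2$ with $k\le9$, and for minimal ruled surfaces containing a negative curve.

**Corollary D.** *Let $\omega_t$ be a path of symplectic forms with canonical class $K$ on a closed connected four-manifold $X$ with $b^+=1$. Let $\mathcal N$ be the set of integral classes $C$ with $C^2<0$ and $C^2+K\cdot C\ge-2$. The walls $C^\perp$, $C\in\mathcal N$, are locally finite in $\{a^2>0\}$. If $\{C\in\mathcal N:[\omega_t]\cdot C>0\}$ is independent of $t$, then so is the weak homotopy type of $B(\mathrm{Symp}(X,\omega_t)\cap\mathrm{Diff}_0(X))$.*

Such stability was known for rational surfaces with $\chi\le12$ [ALLP]. For blown-up irrational ruled surfaces it was conjectured, and proved in part, by Buşe–Li [BL].

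We use McDuff's framework [M2], and the idea of comparing integrable and non-integrable strata comes from [AGK].

## 2. Inflation along singular curves

Let $(X,J)$ be a closed almost complex four-manifold with a Hermitian metric. A *curve* is the image of a simple $J$-holomorphic map from a closed connected Riemann surface. We use three standard facts: a curve is embedded off a finite set, distinct curves meet in a finite set, and a curve has area $O(r^2)$ in balls of radius $r$.

A class is *taming* if it contains a closed form that is positive on all complex lines. Taming classes form an open convex cone.

**Theorem 2.1.** *Let $h$ be a taming class, let $C_1,\dots,C_k$ be distinct curves, and let $t_i\ge0$. If $a=h+\sum t_i[C_i]$ satisfies $a\cdot C_i>0$ for all $i$, then $a$ is taming.*

For one embedded curve this is the tame inflation lemma of [M2, Bu2], whose proof was completed in [CPP]. We argue instead by Sullivan's duality [Su].

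A finite positive measure $\mu$ on the unit tangent bundle $SX$ defines a current
$$T_\mu(\alpha)=\int\alpha(v,Jv)\,d\mu(v).$$
Call $\mu$ *closed* if $T_\mu$ vanishes on exact forms. For $Y\subset X$, write $\mu_Y$ for the part of $\mu$ lying over $Y$, and $\mu(Y)$ for its mass. Below, $c$ denotes constants independent of all small parameters.

The first lemma is of Skoda–El Mir type; see [El] for related almost complex results.

**Lemma 2.2.** *Let $\mu$ be closed. Then $\mu(\{x\})=0$ for all $x\in X$. For every curve $C$ there is $s\ge0$ with $T_{\mu_C}=s\int_C$.*

*Proof.* In coordinates $y$ centred at $x$, take a 1-form $\beta$ with linear coefficients such that $d\beta$ tames $J$ at $x$. Let $\chi$ be a cutoff equal to 1 near 0. The forms $d(\chi(y/r)\beta)$ are uniformly bounded. As $r\to0$ they tend to zero away from $x$, and they equal $d\beta$ at $x$. Dominated convergence gives $\mu(\{x\})=0$.

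Near a smooth point write $C=\{w=0\}$, where $w=w_1+iw_2$ is a submersion, $|w|\le\frac12$, and $dw$ is complex linear at points of $C$. For a unit vector $v$ put $q=|dw(v)|$. Since $|dw(Jv)-i\,dw(v)|\le c|w|$,
$$dw_1\wedge dw_2(v,Jv)\ge\tfrac12q^2-c|w|^2 .$$
For $0<r,\delta\le\frac12$ put
$$\rho=(|w|^2+r^2)^{1/2},\qquad \eta=\tfrac12\rho^{2\delta-2}(w_1dw_2-w_2dw_1).$$
Then
$$d\eta=\rho^{2\delta-2}\big[1-(1-\delta)|w|^2/\rho^2\big]\,dw_1\wedge dw_2,$$
and the bracket lies in $[\delta,1]$. For a cutoff $0\le\phi\le1$ supported in the chart, it follows that
$$d(\phi^2\eta)(v,Jv)\ge\tfrac\delta2\phi^2\rho^{2\delta-2}q^2-c\,\phi\,\rho^{\delta-1}q-c .$$
Put $I=\int\phi^2\rho^{2\delta-2}q^2\,d\mu$. Closedness and Cauchy–Schwarz give $\frac\delta2I\le cI^{1/2}+c$. Hence
$$I\le c\,\delta^{-2}.\tag{2.1}$$
Over $C$ we have $\rho=r$. Letting $r\to0$ in (2.1) shows that $\phi q=0$ holds $\mu_C$-almost everywhere. So $\mu_C$ is carried by vectors tangent to $C$.

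Now let $\beta$ be a 1-form supported where $\phi=1$. Closedness gives
$$T_\mu(\rho^\delta d\beta)=-T_\mu(d(\rho^\delta)\wedge\beta).$$
The integrand on the right vanishes over $C$ and is bounded by $c\delta(\rho^{\delta-1}q+1)$. Split the integral at $|w|=\varepsilon<1$ and use (2.1):
$$|T_\mu(\rho^\delta d\beta)|\le c\,\mu(\{0<|w|<\varepsilon\})^{1/2}+c\,\delta/\varepsilon .$$
Let $r\to0$, then $\delta\to0$, then $\varepsilon\to0$. We obtain $T_{\mu_{X\setminus C}}(d\beta)=0$, and hence $T_{\mu_C}(d\beta)=0$.

By a partition of unity, $T_{\mu_C}$ restricts to a closed top-dimensional current on the smooth part of $C$. That part is connected, so the current is a constant multiple of integration. The singular points carry no mass. ∎

**Lemma 2.3.** *If $\mu$ is closed and $C$ is a curve with $\mu(C)=0$, then $[T_\mu]\cdot C\ge0$.*

*Proof.* We construct closed forms $\theta_r$, Poincaré dual to $C$ and supported in its $cr$-neighbourhood $U_r$, such that
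$$\theta_r(v,Jv)\ge-c\quad\text{for all }v\in SX.\tag{2.2}$$
This suffices, since then $[T_\mu]\cdot C=T_\mu(\theta_r)\ge-c\,\mu(U_r)\to0$.

Unit simple bivectors $\zeta,\xi$ in oriented $\mathbb R^4$ have self-dual and anti-self-dual parts of squared norm $\frac12$. Hence
$$\mathrm{vol}(\zeta\wedge\xi)=\tfrac12|\zeta^--\xi^-|^2-\tfrac12|\zeta^+-\xi^+|^2 .$$
All complex lines have the same self-dual part. So if $\zeta$ is a complex line and $\xi$ is within $cr$ of one, then
$$\mathrm{vol}(\zeta\wedge\xi)\ge-cr^2.\tag{2.3}$$
(This quadratic error also plays a role in [O].)

Choose vector fields $V_1,\dots,V_N$ spanning $TX$, and let $f_t$ be the time-one flow of $\sum t_iV_i$. Let $\chi_r(t)=r^{-N}\chi(t/r)$, where $\chi\ge0$ is a bump function on $\mathbb R^N$ of integral one. For small $t$, the maps $t\mapsto f_t(y)$ are submersions, uniformly in $y\in X$. So integration along fibres gives a smooth form $\theta_r$ with
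$$\int_X\theta_r\wedge\alpha=\int\chi_r(t)\Big(\int_Cf_t^*\alpha\Big)dt\quad\text{for all 2-forms }\alpha .$$
It is closed, dual to $C$, and supported in $U_r$. Moreover, the image of $\chi_r\,dt$ under $t\mapsto f_t(y)$ is supported in $B(y,cr)$ and has density at most $cr^{-4}$.

Let $V$ be any vector field and take $\alpha=\mathrm{vol}(V,JV,\cdot,\cdot)$. The tangent planes of $f_t(C)$ are within $cr$ of complex lines. By (2.3), the density bound, Fubini and the area bound,
$$\begin{aligned}\int_X\theta_r(V,JV)\,\mathrm{vol}
&\ge-cr^2\int_C\int\chi_r(t)\,|V(f_t(y))|^2\,dt\,dA(y)\\
&\ge-cr^{-2}\int_X|V(x)|^2\,\mathrm{Area}(C\cap B(x,cr))\,\mathrm{vol}\\
&\ge-c\int_X|V|^2\,\mathrm{vol}.\end{aligned}$$
The constant does not depend on $V$, so (2.2) follows. ∎

*Proof of Theorem 2.1.* Suppose $a$ is not taming. The functions $v\mapsto\alpha(v,Jv)$, for $\alpha$ representing $a$, form an affine subspace of $C^0(SX)$ that misses the open cone of positive functions. Hahn–Banach gives a closed $\mu\ne0$ with $[T_\mu]\cdot a\le0$.

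Let $\mu'$ be the part of $\mu$ off $\bigcup C_i$. By Lemma 2.2, $T_\mu=T_{\mu'}+\sum s_i\int_{C_i}$ with $s_i\ge0$, so $\mu'$ is closed. Then
$$[T_\mu]\cdot a=[T_{\mu'}]\cdot h+\sum t_i\,[T_{\mu'}]\cdot C_i+\sum s_i\,a\cdot C_i .$$
Every term is nonnegative, the middle ones by Lemma 2.3. The first is positive if $\mu'\ne0$, and otherwise some $s_i$ is positive. This is a contradiction. ∎

*Proof of Theorem C.* Necessity is clear. For sufficiency we use a standard consequence of Taubes' theorem $SW=Gr$ and wall crossing:

> If $b^+=1$ and $b$ is a rational class with $b^2>0$ and $b\cdot[\omega]>0$, then for every $\omega$-tame $J$ some positive multiple of $b$ is a sum of classes of $J$-curves.

Indeed, for large divisible $N$ the class $K-Nb$ has negative area, so its Seiberg–Witten invariant vanishes. By symmetry and wall crossing, that of $Nb$ is nonzero [LL, Lemmas 2.3 and 3.3(1)]. The corresponding Gromov invariant is then nonzero [LL, §2.3], and Gromov compactness gives the curves for every tame $J$.

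Choose $\varepsilon>0$ small and a rational class $b$ very close to $a-\varepsilon[\omega]$. Then $h=a-b$ is taming, and $b=\sum t_i[C_i]$ with $t_i>0$. We have $a\cdot C_i>0$, by hypothesis if $C_i^2<0$ and by the light cone lemma if $C_i^2\ge0$. Theorem 2.1 applies. ∎

*Proof of Corollary D.* For $a$ in a compact subset of $\{a^2>0\}$, the intersection form is uniformly negative definite on $a^\perp$. So $C\in\mathcal N\cap a^\perp$ satisfies $\|C\|^2\le c(1+\|C\|)$. This proves local finiteness.

Let $\Omega_t$ be the space of symplectic forms with class $[\omega_t]$ and canonical class $K$. Let $\mathcal A_t$ be the space of $J$ tamed by some form in $\Omega_t$. By adjunction, the negative curves of such a $J$ have classes in $\mathcal N$. So by Theorem C, $\mathcal A_t=\mathcal A$ is independent of $t$.

The space of taming pairs projects to $\Omega_t$ and to $\mathcal A$ by $\mathrm{Diff}_0$-equivariant weak equivalences, as in [M2, Lemma 2.1]. The component of $\mathcal A$ corresponding to $\omega_t$ is independent of $t$, because tame structures can be chosen continuously in $t$. By Moser's theorem, the Borel construction of this component is $B(\mathrm{Symp}(X,\omega_t)\cap\mathrm{Diff}_0)$. ∎

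## 3. Reduction to fibred almost complex structures

Return to $M$ and put $G=\mathrm{Symp}(M,\omega_\lambda)$. Let $\mathcal D$ be the group of fibre-preserving diffeomorphisms of $M$ that preserve the orientations of base and fibre. By uniformization with parameters [EE], $\mathcal D$ acts transitively, with local sections, on the contractible space of positively oriented fibrewise complex structures. The stabilizer of the standard one is $\mathcal H$. Hence $\mathcal H\to\mathcal D$ is a weak equivalence.

Let $\mathcal J$ be the space of almost complex structures that preserve $T^v=\ker d\pi$ and induce the given orientations on $T^v$ and $TM/T^v$. For $J\in\mathcal J$ and $v\neq0$ we have $\pi^*\sigma(v,Jv)\ge0$. Equality holds only for vertical $v$, where $\tau(v,Jv)>0$. So $\omega_\Lambda$ tames $J$ for all large $\Lambda$, and $J$ has canonical class $-2A+(2g-2)F$.

Two sections of negative square have negative intersection number, so at most one of them is $J$-holomorphic. Put $n(J)=n$ if $J$ has a holomorphic section of square $-n<0$, and $n(J)=0$ if it has none. Let $\mathcal J_\lambda=\{J\in\mathcal J:n(J)<2\lambda\}$.

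**Proposition 3.1.** *A structure $J\in\mathcal J$ is tamed by a form in class $a_\lambda$ if and only if $J\in\mathcal J_\lambda$.*

*Proof.* By Theorem C it suffices to show that every negative curve $C$ is a section (compare [Z]). Write $[C]=pA+qF$. Since $p=C\cdot F\ge0$ and $2pq<0$, we have $p\ge1$ and $q<0$.

The normalization of $C$, of genus $\gamma$, maps to $\Sigma$ with degree $p$. Kneser's inequality and adjunction give
$$p(2g-2)\le2\gamma-2\le 2pq-2q+p(2g-2).$$
So $q(p-1)\ge0$, which forces $p=1$. By positivity of intersections, $C$ meets every fibre once and transversally. ∎

**Proposition 3.2.** *$BG\simeq\mathcal J_\lambda/\!/\mathcal D$, compatibly with the maps to $B\mathrm{Diff}(M)$.*

*Proof.* The group $G\times\mathcal D$ acts on
$$\mathcal P=\{(J,\phi)\in\mathcal J\times\mathrm{Diff}(M):\phi^*\omega_\lambda\text{ tames }J\}.$$
We compute the two quotients.

Let $\mathcal T$ be the contractible space of $\omega_\lambda$-tame structures. For each $J'\in\mathcal T$, the $J'$-spheres in class $F$ are the fibres of a smooth fibration, which varies continuously with $J'$ ([M1], [M2, §§2.1, 4]). They are the only simple $J'$-spheres, since $F$ generates the spherical classes and $F^2=0$. Thus $(J,\phi)\mapsto\phi_*J$ makes $\mathcal P$ a principal $\mathcal D$-bundle over $\mathcal T$.

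If $(J,\phi)\in\mathcal P$, then $\phi$ preserves orientation. It also fixes $F$, the generator of the spherical classes that has positive area. So it fixes $A$ and $a_\lambda$. By [LM] and Moser's theorem, $(J,\phi)\mapsto(J,\phi^*\omega_\lambda)$ makes $\mathcal P$ a principal $G$-bundle over
$$\mathcal X=\{(J,\omega):J\in\mathcal J,\ d\omega=0,\ [\omega]=a_\lambda,\ \omega\text{ tames }J\}.$$
By Proposition 3.1, $\mathcal X$ projects onto $\mathcal J_\lambda$. The fibres are convex, and local sections exist because taming is an open condition. A partition of unity shows that the projection is a homotopy equivalence. Therefore
$$BG\simeq\mathcal T/\!/G\simeq\mathcal P/\!/(G\times\mathcal D)\simeq\mathcal J_\lambda/\!/\mathcal D .$$
The equivariant projection $\mathcal P\to\mathrm{Diff}(M)$ identifies the two associated $M$-bundles. ∎

## 4. Comparison with integrable structures

**Theorem 4.1.** *The inclusions $\mathcal B_\lambda\subset\mathcal C_\lambda\subset\mathcal J_\lambda$ are weak equivalences of $(2d-2)$-connected spaces.*

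### 4.1 Coordinates

Fix $J_*\in\mathcal B$ and a splitting $T^{1,0}M=H\oplus V$ with $V$ vertical. For $J\in\mathcal J$, the bundle $T^{0,1}_J$ is the graph of a map $\bar H\oplus\bar V\to H\oplus V$ with three components:
$$\nu_h:\bar H\to H,\qquad\nu_v:\bar V\to V,\qquad\nu:\bar H\to V .$$
The only constraints are $|\nu_h|<1$ and $|\nu_v|<1$. This identifies $\mathcal J$ with a convex open subset of a Fréchet space $\mathcal E$.

Suppose $\nu_v=0$. In holomorphic base and fibre coordinates $(z,w)$ for $J_*$, the bundle $T^{0,1}_J$ is spanned by $\partial_{\bar w}$ and $\partial_{\bar z}+a\partial_z+b\partial_w$. It is involutive exactly when $a$ and $b$ are holomorphic in $w$, and then $a$ is constant on fibres. Thus $\mathcal C$ consists of all the integrable $J\in\mathcal J$ that are standard on fibres, and $\mathcal B$ is the part with $a=0$.

Both spaces are therefore intersections of $\mathcal J$ with closed linear subspaces of $\mathcal E$. In particular $\mathcal B$, $\mathcal C$ and $\mathcal J$ are contractible.

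Let $\mathcal Y$ denote any of these three spaces. For $n\ge1$ with $n\equiv e\pmod 2$, define $\mathcal Y^n$, $\mathcal Y^{\le n}$ and $\mathcal Y^{<n}$ by the corresponding conditions on $n(J)$. Then $\mathcal Y_\lambda=\mathcal Y^{<m}$. Put $d_n=n+g-1$.

### 4.2 The strata

Let $\mathcal S_n$ be the space of smooth sections of square $-n$, that is, of smooth line subbundles of $E$ of degree $(n+e)/2$. The connected group $\mathcal G_0$ acts transitively on it, with local sections.

**Lemma 4.2.** *The set $\mathcal Y^{<n}$ is open in $\mathcal Y$. The map $\mathcal Y^n\to\mathcal S_n$ taking $J$ to its negative section is a fibre bundle with contractible fibres. Hence $\mathcal B^n\subset\mathcal C^n\subset\mathcal J^n$ are weak equivalences.*

*Proof.* Let $J_i\to J$ with $n(J_i)\ge n$. For large $i$ these structures have a common taming form. So $n(J_i)$ is bounded, and after passing to a subsequence it equals a constant $n'$.

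A subsequence of the negative sections has a Gromov limit. Since the limit has intersection number one with $F$, it consists of one section and $k\ge0$ fibres. That section has square $-n'-2k$, so $n(J)\ge n'$. This proves openness. If $n(J)=n'$, then $k=0$. The section carries all the genus, so the limit has no other components and the convergence is smooth. Thus $\mathcal Y^n\to\mathcal S_n$ is continuous.

The map is $\mathcal G_0$-equivariant, hence locally trivial. Given $s\in\mathcal S_n$, choose $J_*$ so that $s$ is holomorphic, and choose $H$ tangent to $s$. The fibre over $s$ is then the convex set $\{J\in\mathcal Y:\nu|_s=0\}$. ∎

**Lemma 4.3.** *Near each $J_0\in\mathcal J^n$, the pair $(\mathcal J,\mathcal J^n)$ is homeomorphic to $(U\times\mathbb R^{2d_n},U\times0)$, with $U$ convex and open in a Fréchet space. If $J_0\in\mathcal Y$, the chart can be chosen to take $\mathcal Y$ to $U'\times\mathbb R^{2d_n}$, where $U'$ is the intersection of $U$ with a closed linear subspace.*

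*Proof.* For a section $s$ put
$$j_{J,s}=d\pi\circ J\circ ds,\qquad\Phi(J,s)=J\circ ds-ds\circ j_{J,s}.$$
Then $j_{J,s}$ is a complex structure on $\Sigma$. The form $\Phi(J,s)$ has vertical values, is antilinear for $(j_{J,s},J)$, and vanishes exactly when the image of $s$ is $J$-holomorphic.

Let $s_0$ be the negative section of $J_0$. Identify a neighbourhood of it fibrewise with $N=s_0^*T^v$. For $(J,s)$ near $(J_0,s_0)$, antilinearity shows that $\Phi=0$ if and only if $\Phi^{0,1}=0$, where the type is taken with respect to the structures at $(J_0,s_0)$.

We view $\Phi^{0,1}$ as a $C^1$ map from structures of class $C^2$ and sections of class $W^{1,4}$ to forms of class $L^4$. Its derivative in $s$ is
$$D\xi=J_0\,\nabla\xi-\nabla\xi\circ j_{J_0,s_0}+(\text{order zero}).$$
This is $2J_0$ times a real-linear Cauchy–Riemann operator on $N$. Since $\deg N=-n<0$, the similarity principle shows that $D$ is injective. By Riemann–Roch, its image has a complement $W$ of real dimension $2d_n$, which we take to consist of smooth forms.

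By the implicit function theorem, each $J$ near $J_0$ determines a unique $s$ near $s_0$ with
$$\kappa(J):=\Phi^{0,1}(J,s)\in W,$$
and $\kappa$ is $C^1$. Elliptic regularity and the continuity in Lemma 4.2 show that $\kappa^{-1}(0)=\mathcal J^n$ near $J_0$.

For a $J_0$-antilinear map $B:TM/T^v\to T^v$, the path $J_0+tB$ lies in $\mathcal J$, and $\Phi(J_0+tB,s_0)=tB\circ ds_0$. Every element of $\Omega^{0,1}(N)$ has the form $B\circ ds_0$, so $d\kappa$ is onto.

If $J_0$ lies in $\mathcal B$ or $\mathcal C$, we may take $B$ holomorphic along fibres, because the evaluation map $\mathfrak{sl}(E)\to N$ is onto. The path then stays in $\mathcal B$ or $\mathcal C$, respectively. So in every case there is a subspace $W'\subset\mathcal E$, tangent to $\mathcal Y$, that $d\kappa$ maps isomorphically onto $W$.

Write $\mathcal E=\mathcal E_0\oplus W'$ with $\mathcal E_0$ closed, taking $J_0$ as origin. By the finite-dimensional inverse function theorem with parameters, $(x,y)\mapsto(x,\kappa(x+y))$ is a homeomorphism near the origin. It gives the required chart. ∎

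### 4.3 Proof of Theorem 4.1

We recall two facts about a closed subset $Z$ of a metrizable, locally contractible space $Y$, when $Z$ has charts $(U\times\mathbb R^k,U\times 0)$ as above. First, the pair $(Y,Y\setminus Z)$ is $(k-1)$-connected, by general position applied one chart at a time. Second, for any coefficient group $\Bbbk$ there is a Thom isomorphism
$$H^i(Y,Y\setminus Z;\Bbbk)\cong H^{i-k}(Z;o\otimes\Bbbk),\tag{4.1}$$
where $o$ is the normal orientation system. Indeed, the local cohomology sheaves along $Z$ vanish except in degree $k$, where they equal $o\otimes\Bbbk$. This description also shows that (4.1) is natural for inclusions that have the form $U'\times\mathbb R^k\subset U\times\mathbb R^k$ in charts.

Let $\mathcal Y=\mathcal B$ or $\mathcal C$. By Lemmas 4.2 and 4.3 and by (4.1), the inclusion
$$(\mathcal Y^{\le n},\mathcal Y^{<n})\to(\mathcal J^{\le n},\mathcal J^{<n})$$
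is an isomorphism on cohomology with all field coefficients, hence on integral homology. Apply the five lemma successively for $n=m,m+2,\dots$ and pass to the increasing open union. This gives
$$H_*(\mathcal Y,\mathcal Y_\lambda)\cong H_*(\mathcal J,\mathcal J_\lambda).$$
Since $\mathcal Y$ and $\mathcal J$ are contractible, $\mathcal Y_\lambda\to\mathcal J_\lambda$ is a homology isomorphism.

All the removed strata have codimension at least $2d$, so both spaces are $(2d-2)$-connected. If $d\ge2$, Whitehead's theorem finishes the proof.

It remains to treat $d=1$, that is, $g=e=m=1$. It suffices to show that the three spaces are simple, since Whitehead's theorem holds for simple spaces.

On an elliptic curve, there is exactly one stable rank two bundle with a given odd determinant [At]. So $\mathcal B_\lambda$ is a single free $\mathcal G_0$-orbit. The isomorphism between two such bundles spans the one-dimensional kernel of an elliptic operator, so it varies continuously. The flat connection gives a base point of the orbit for each $j$. Hence $\mathcal B_\lambda\cong\mathcal G_0$, and $\mathcal C_\lambda$ is the product of $\mathcal G_0$ with the contractible space of all $j$. Both are simple.

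For $\mathcal J_\lambda$, use the fibration $\mathcal J_\lambda\to BG\to B\mathcal D$ from Proposition 3.2. For this manifold, $\pi_0G\to\pi_0\mathrm{Diff}(M)$ is injective [SS, Theorem 0.1]. So $\pi_1BG\to\pi_1B\mathcal D$ is injective, and $\pi_1\mathcal J_\lambda\to\pi_1BG$ is trivial. The action of the fundamental group of a fibre on its homotopy groups factors through the fundamental group of the total space. Hence $\mathcal J_\lambda$ is simple. ∎

## 5. Proof of Theorem A

**(1)** Proposition 3.2, Theorem 4.1 and $\mathcal H\simeq\mathcal D$ give $BG\simeq\mathcal C_\lambda/\!/\mathcal H$. The extension $\mathcal G\to\mathcal H\to\mathrm{Diff}^+(\Sigma)$ gives a fibration over $B\mathrm{Diff}^+(\Sigma)$ with fibre $\mathcal C_\lambda/\!/\mathcal G\simeq\mathcal B_\lambda/\!/\mathcal G$.

**(2)** The space $Y=\mathcal B_\lambda/\!/\mathcal G_0$ is simply connected, because $\mathcal B_\lambda$ is either simply connected or a free orbit. The group $\mathrm{Diff}_0(\Sigma)$ is contractible for $g\ge2$ and equivalent to the translation group for $g=1$ [EE]. So by (1), the map $Y\to BG$ is an isomorphism on $\pi_i$ for $i\ge3$. On $\pi_2$ it is injective, with image the kernel $\Pi$ of the evaluation map $\pi_1G\to H_1(M)=H_1(\Sigma)$.

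For a loop in $G$, the product of its flux with $[\omega_\lambda]$ is a fixed nonzero multiple of the Poincaré dual of its orbit class. Multiplication by $[\omega_\lambda]$ is injective on $H^1(M;\mathbb R)$. So $\Pi$ is the kernel of the flux, which is $\pi_1\mathrm{Ham}$. Also $\pi_i\mathrm{Ham}=\pi_iG$ for $i\ge2$; see [MS, Chapter 10].

Thus $Y$ and $B\mathrm{Ham}$ are both weakly equivalent to the homotopy fibre of $BG_0\to K(\pi_1G/\Pi,2)$, where $G_0$ is the identity component of $G$.

**(3)** Let $\mathcal K\subset\mathcal T$ be the space of compatible integrable structures, and put
$$\mathcal P'=\{(J,\phi)\in\mathcal P:J\in\mathcal C,\ \phi_*J\in\mathcal K\}.$$
By uniformization with parameters and §4.1, $\mathcal P'\to\mathcal K$ is a principal $\mathcal H$-bundle. As in Proposition 3.2, $\mathcal P'$ is also a principal $G$-bundle over the space $\mathcal X'$ of pairs $(J,\omega)$ with $J\in\mathcal C$ and $\omega$ Kähler in class $a_\lambda$.

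The projection $\mathcal X'\to\mathcal C_\lambda$ has convex fibres. They are nonempty by the description of the ample cone of a ruled surface [Ha, V.2.20–21] and convexity of the Kähler cone.

This projection also has local sections. Let $\omega$ be Kähler for $J_0$. Since $h^{0,2}=0$, for $J$ near $J_0$ we can put
$$\eta_J=\bar\partial_J^*\Delta_J^{-1}\omega_J^{0,2},$$
using a continuous family of Hermitian metrics. Then $\omega-d(\eta_J+\bar\eta_J)$ is Kähler for $J$ and depends continuously on $J$. Hence $\mathcal X'\simeq\mathcal C_\lambda$.

By Theorem 4.1, $\mathcal X'\to\mathcal X$ is a weak equivalence, and therefore so is $\mathcal P'\to\mathcal P$. Comparing the fibrations $\mathcal H\to\mathcal P'\to\mathcal K$ and $\mathcal D\to\mathcal P\to\mathcal T$ gives $\mathcal K\simeq\mathcal T$, which is contractible. ∎

## 6. Proof of Corollary B

**(1)** In these ranges $\mathcal B_\lambda$ is the semistable locus. We may pass to Sobolev completions without changing weak homotopy types.

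For $e=1$, the semistable locus is a principal $\mathcal G_0$-bundle over $N_g$ [AB, §9]. For $e=0$, the Yang–Mills flow retracts it onto the flat $SU(2)$-connections, equivariantly for the unitary gauge group [Da, Ra]. Dividing by the based gauge group leaves $\mathrm{Hom}(\pi_1\Sigma,SU(2))$ with its $SO(3)$-action. Now apply Theorem A(2).

**(2)** The case $g=1$ is in [M2, SS], so let $g\ge2$. Then $d\ge2$ and $\mathcal C_\lambda$ is simply connected. Hence $\pi_0G\cong\pi_0\mathcal H$, compatibly with the maps to $\pi_0\mathrm{Diff}(M)$. This gives the exact sequence. It remains to show that $\pi_0\mathcal H\to\pi_0\mathrm{Diff}(M)$ is injective.

An element of the kernel induces the trivial outer automorphism of $\pi_1\Sigma$. So it is represented by some $\phi\in\mathcal G$, with class $\delta\in H^1(\Sigma;\mathbb Z/2)$. Its mapping torus is an $S^2$-bundle $p:M_\phi\to\Sigma\times S^1$ with
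$$w_2(TM_\phi)=p^*(e[\sigma]+\delta\cup t),$$
where $t$ generates $H^1(S^1;\mathbb Z/2)$. By the Gysin sequence, $p^*$ is injective in degree two.

An isotopy from $\phi$ to the identity gives a diffeomorphism $M\times S^1\to M_\phi$ over $S^1$ that is the identity on one fibre. Since $\pi_1\Sigma$ has trivial centre, it induces the identity on $\pi_1\Sigma\times\mathbb Z$. It therefore commutes up to homotopy with the projections to the aspherical space $\Sigma\times S^1$. Comparing $w_2$ gives $\delta=0$.

**(3)** We follow Kirwan's approach to Mumford's conjecture [Ki]. Rationally we may replace $\mathcal G_0$ by its connected double cover $\widetilde{\mathcal G}=\Gamma(SL(E))$. Write $H^*_{eq}$ for rational $\widetilde{\mathcal G}$-equivariant cohomology. Let $\mathbb E$ be the universal bundle on $(\mathcal B/\!/\widetilde{\mathcal G})\times\Sigma$, and put $P_n=\mathrm{Pic}^{(n+e)/2}(\Sigma)$. We use three results of Atiyah–Bott [AB, §§2, 7, 9].

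* $H^*_{eq}(\mathcal B)=R$, where $\alpha,\psi_i,\beta$ are the Künneth components of $c_2(\mathrm{End}\,\mathbb E)$.
* $H^*_{eq}(\mathcal B^n)=H^*(P_n)[u]$. Here the map $\ell:\mathcal B^n\to P_n$ records the destabilizing line subbundle, and $u$ is the first Chern class of its fibre at a point.
* The Gysin sequences
$$0\to H_{eq}^{*-2d_n}(\mathcal B^n)\xrightarrow{i_*}H_{eq}^*(\mathcal B^{\le n})\to H_{eq}^*(\mathcal B^{<n})\to0$$
are exact.

Hence $H_{eq}^*(\mathcal B^{<n})=R/I_n$, where $I_n$ vanishes in degrees below $2d_n$ and $I_n/I_{n+2}$ is the image of $i_*$. The Poincaré series of $R/I_m$ is
$$\frac{(1+t^3)^{2g}}{(1-t^2)(1-t^4)}-\sum_{k\ge0}t^{2d+4k}\,\frac{(1+t)^{2g}}{1-t^2},$$
which is the stated formula.

Let $\mathbb L_n$ be a Poincaré bundle on $P_n\times\Sigma$. Let $W_n$ be minus the index of $\bar\partial$ along $\Sigma$ on $\mathrm{Hom}(\mathbb L_n,\mathbb E)$. It has rank $n+2g-2$, and Grothendieck–Riemann–Roch expresses its Chern classes in $R\otimes H^*(P_n)$. We claim that $I_m$ is generated by
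$$\int_{P_n}c_{n+2g-1}(W_n)\,x,\qquad x\in H^*(P_n),\quad n=m,m+2,\dots\tag{6.1}$$

Over $\mathcal B^{\le n}\times P_n$, the kernel of $\bar\partial$ is nonzero exactly on the graph of $\ell$, where it is one-dimensional. The family degenerates transversally there, because $\mathfrak{sl}(E)\to\mathrm{Hom}(L,E)$ is onto for every line subbundle $L$. By the Porteous formula, $c_{n+2g-1}(W_n)$ is dual to the graph. So the class (6.1) restricts on $\mathcal B^{\le n}$ to $\pm i_*\ell^*x$. In particular it lies in $I_n$.

On $\mathcal B^n$ we have $c_2(\mathrm{End}\,\mathbb E)=-(2c_1(\mathbb L)-c_1(\mathbb E))^2$, where $\mathbb L$ is the destabilizing subbundle. So $\alpha$ restricts to $-4nu$ modulo $H^2(P_n)$, and $H^*(P_n)$ generates $H_{eq}^*(\mathcal B^n)$ as an $R$-module. The classes (6.1) for a given $n$ therefore generate $I_n/I_{n+2}$. Since $d_n\to\infty$, the claim follows.

**(4)** Here $m=2k+2$, $d\ge2$ and $4k+2g=2d-2$. The map in the statement is induced by $\mathcal C_\lambda\subset\mathcal C_{\lambda'}$. Since $\mathcal C_{\lambda'}$ is $(2d+2)$-connected, the kernel in question is the kernel of the last map in the exact sequence
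$$\pi_{2d-1}\mathcal H\to\pi_{2d-1}\mathcal C_\lambda\to\pi_{2d-1}BG\to\pi_{2d-1}B\mathcal H .$$

The stratum $\mathcal C^m$ is connected, and its normal spaces $H^1(\Sigma,N)$ are complex. By (4.1) and the Hurewicz theorem, $\pi_{2d-1}\mathcal C_\lambda\cong\mathbb Z$, generated by a sphere linking $\mathcal C^m$.

The first map in the sequence is zero. Indeed, $\pi_i\mathcal H\otimes\mathbb Q=H^{3-i}(\Sigma;\mathbb Q)$ for $i\ge2$. So $\pi_{2d-1}\mathcal H$ is torsion if $d>2$. If $d=2$, it is rationally generated by the constant rotations of $S^2$, which fix the product complex structure. Hence the kernel is infinite cyclic, generated by the image $\rho$ of the linking sphere.

Take $J_0\in\mathcal C^m$ given by $E=L\oplus L^{-1}$ with $\deg L=m/2$. The circle $\mathrm{diag}(1,e^{i\theta})$ in $\mathcal G$ fixes $J_0$. It acts with weight one on the normal slice $H^1(\Sigma,L^{-2})\cong\mathbb C^d$, realized by harmonic forms. A small sphere in this slice gives a map
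$$f:\mathbb{CP}^{d-1}\simeq S^{2d-1}/\!/S^1\to\mathcal C_\lambda/\!/\mathcal H\simeq BG,$$
and $f$ takes the Hopf class $h\in\pi_{2d-1}\mathbb{CP}^{d-1}$ to $\rho$.

The symmetric product map $(S^2)^d\to\mathbb{CP}^d$ has degree $d!$ and takes the fat wedge into $\mathbb{CP}^{d-1}$. So, as in [Bu1, §3], $d!\,h$ lies in the $d$-fold Whitehead product of the generator of $\pi_2\mathbb{CP}^{d-1}$. Applying $f$ and desuspending proves the claim. ∎
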